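\documentclass[12pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\swapnumbers
\newtheoremstyle{numpar}{6pt}{6pt}{}{}{}{\ }{ }{}
\theoremstyle{numpar}
\newtheorem{num}{\unskip}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[num]{Theorem}
\newtheorem{lemma}[num]{Lemma}
\newtheorem{prop}[num]{Proposition}
\newtheorem{corollary}[num]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[num]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[num]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
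\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\calclayout

\title{Hypergeometric Motives and Potential Automorphy in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every nilpotent $n\times n$ matrix $N$ we construct a family of motives of rank $n$ with big monodromy, with Hodge numbers at most $1$, and with monodromy $\exp(N)$ at infinity. A'Campo found such families for $n\le 5$ inside the Dwork family. We show that the Dwork family does not suffice for large $n$.

We deduce that every mod $\ell$ representation of the Galois group of a CM field potentially has an ordinary automorphic lift with monodromy $N$ at prescribed places, unless $N$ has three or more Jordan blocks and all their sizes are divisible by $\ell$. One of our families descends projectively to a totally real field. With it we prove that, for odd $\ell$, every odd mod $\ell$ representation of the Galois group of a totally real field becomes automorphic over a totally real extension. No self-duality is assumed.
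\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $n,d\ge 2$. The equations
\[
u_1\cdots u_n=1,\qquad y_i^d=1-u_i^d\quad(i<n),\qquad y_n^d=1-tu_n^d
\]
define a family of varieties over the $t$-line. Eigenspaces in their middle cohomology give hypergeometric motives $M_t$ of rank $n$ over $\Q(\mu_d)$. Given a nilpotent $n\times n$ matrix $N$, A'Campo \cite{AC} singled out three conditions which make a family of motives useful for potential automorphy with prescribed monodromy.
\begin{enumerate}
\item[(BM)] The Zariski closure of the geometric monodromy group contains $\SL_n$.
\item[(R)] For each complex embedding of the coefficient field, no Hodge number exceeds $1$.
\item[(UM)] The monodromy around $t=\infty$ is conjugate to $\exp(N)$.
\end{enumerate}
A computer search among the summands of the Dwork family produced examples for $n\le5$ and some for $n=6$, and the main theorem of \cite{AC} is a potential automorphy theorem for these cases. That paper leaves open whether there is a general construction, and whether Dwork hypersurfaces are enough. We answer both questions and extend the potential automorphy theorem to all $n$. We also prove a version over totally real fields.

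\subsection{Families of Motives}

\begin{num}
A hypergeometric motive depends on a tuple $(\alpha_1,\dots,\alpha_n;\beta_1,\dots,\beta_n)$ of elements of $\Z/d\Z$. The multiplicities of the $\alpha_i$ and of the $\beta_j$ are the sizes of the Jordan blocks at $t=0$ and $t=\infty$. Condition (R) says that the $\alpha_i$ and the $\beta_j$ lie in disjoint arcs of the circle, and still do so after multiplication by any unit modulo $d$.

In the Dwork family the $\beta_j$ are distinct. So $N$ has to be encoded in the $\alpha_i$, and this conflicts with (R). Once the $\beta_j$ may repeat, we can take all $\alpha_i=0$, which makes (R) automatic, and encode $N$ in the $\beta_j$.
\end{num}

\begin{theorem}[= Corollaries \ref{families_cor} and \ref{dwork_cor}]
For every $n\ge2$ and every nilpotent $n\times n$ matrix $N$, there is a family of motives of rank $n$ satisfying (BM), (R) and (UM). There is an absolute constant $r_0$ such that, for $n>r_0$, a summand of the Dwork family can have these properties only if $N$ is a single Jordan block.
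\end{theorem}

\subsection{Galois Representations}

\begin{num}
CM fields are imaginary in this paper. Let $F$ be CM or totally real, and let $\iota:\Qbar_\ell\cong\CC$. For a cohomological cuspidal automorphic representation $\Pi$ of $\GL_n(\A_F)$, we write $r_\iota(\Pi)$ for the Galois representation of \cite{HLTT} and $\overline{r_\iota(\Pi)}$ for its semisimplified reduction. We say that $\Pi$ has weight $0$ if $\Pi_\infty$ has the infinitesimal character of the trivial representation. Ordinarity is as in \cite[\S5]{Ger}. For $F$ totally real and $\ell>2$, we call $\rhobar:G_F\to\GL_n(\overline\F_\ell)$ \emph{odd} if, for each complex conjugation, the dimensions of the two eigenspaces differ by at most $1$.

The next two theorems are cases of Theorem \ref{main_thm} (see Remark \ref{special_case_rem}).
\end{num}

\begin{theorem}\label{intro_cm}
Let $n\ge2$. Suppose given
\begin{itemize}
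\item a prime $\ell$ and an isomorphism $\iota:\Qbar_\ell\cong\CC$,
\item a CM field $F$ and a finite extension $F^{avoid}/F$,
\item a continuous semisimple representation $\rhobar:G_F\to\GL_n(\overline\F_\ell)$,
\item a finite set $S$ of finite places of $F$ not dividing $\ell$,
\item a nilpotent $n\times n$ matrix $N$ which has at most two Jordan blocks, or has a Jordan block of size prime to $\ell$.
\end{itemize}
Then there are a Galois CM extension $F'/F$, linearly disjoint from $F^{avoid}$ over $F$, and an $\iota$-ordinary cuspidal automorphic representation $\Pi$ of $\GL_n(\A_{F'})$ of weight $0$ such that
\[
\overline{r_\iota(\Pi)}\cong\rhobar|_{G_{F'}}
\]
and $WD(r_\iota(\Pi)|_{G_{F'_w}})^{F-ss}$ is pure, hence generic, with monodromy operator conjugate to $N$ for every $w$ above $S$. The image of $r_\iota(\Pi)$ is Zariski dense in $\GL_n$.
\end{theorem}

\begin{num}
The condition on $N$ is empty if $\ell\nmid n$ or $\ell>n/3$, and in particular if $n\le5$. By comparison, the theorem of \cite{AC} needs a parameter from a finite table, so that $n\le6$. It also assumes that $F\supset\mu_d$, that the prescribed places are prime to $d$, that $\ell$ is large and congruent to $1$ modulo $d$, and that $\rhobar$ has values in $\GL_n(\F_\ell)$ and a specified determinant.

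Qian \cite{Qian} proved potential automorphy of an arbitrary $\rhobar$ over CM fields, without prescribing the monodromy. The problem of prescribing it also comes up in work of Matsumoto \cite[\S1.2.1]{Mat}, who avoids it by a tensor product argument. That work already covers the application to local-global compatibility made in \cite{AC}, so we do not return to it.
\end{num}

\begin{theorem}\label{intro_tr}
Let $n\ge2$, let $\ell$ be an odd prime and let $\iota:\Qbar_\ell\cong\CC$. Let $F$ be a totally real field, $F^{avoid}/F$ a finite extension, and $\rhobar:G_F\to\GL_n(\overline\F_\ell)$ a continuous, semisimple and odd representation. Then there are a totally real Galois extension $F'/F$, linearly disjoint from $F^{avoid}$ over $F$, and an $\iota$-ordinary cuspidal automorphic representation $\Pi$ of $\GL_n(\A_{F'})$ of weight $0$ with $\overline{r_\iota(\Pi)}\cong\rhobar|_{G_{F'}}$. The image of $r_\iota(\Pi)$ is Zariski dense in $\GL_n$.
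\end{theorem}

\begin{num}
This is a potential form of the Serre-type conjecture for $\GL_n$ of \cite{ADP}. Oddness is necessary by \cite{CLH}. The case $n=2$ goes back to Taylor \cite{Tay}, and essentially self-dual representations are treated in \cite{HSBT, BLGGT}. Qian's construction adjoins roots of unity and so does not give a totally real $F'$. As far as I know, Theorem \ref{intro_tr} is new for general $\rhobar$ in every dimension $n\ge3$. In rank $3$, a family of non-self-dual motives over $\Q$ was found by van Geemen and Top \cite{vGT}.
\end{num}

\begin{num}
The proofs follow the strategy of \cite{HSBT}, as adapted in \cite{Qian, AC}, and use the automorphy lifting theorem of \cite{ten}. Our families have no Fermat fibre, which is where \cite{AC} reads off ordinarity and determinants. We obtain both from a smooth projective model and a theorem of Drinfeld--Kedlaya \cite{DK}. That theorem was used for a similar purpose in \cite{BCGNT}.

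Theorem \ref{main_thm} also prescribes monodromy at places above $\ell$, and it allows three different Jordan types at different places. Three problems remain open here: the pairs $(N,\ell)$ excluded from Theorem \ref{intro_cm}, arbitrary independent Jordan types at several places when $n\ge4$, and the totally real case for $\ell=2$ or with arbitrary $N$. Section \ref{limits_sec} explains the obstacle in the first problem.
\end{num}

\section{The Hypergeometric Family}

Let $K=\Q(\mu_d)\subset\CC$, $\OO=\Z[1/d,\mu_d]$ and
\[
T=\Spec\OO\Big[t,\frac1{t(1-t)}\Big].
\]
The letter $\lambda$ denotes a maximal ideal of $\OO$, with residue field $k_\lambda$ of characteristic $\ell$. Frobenius elements are geometric, and $\chi_{cyc}$ has Hodge--Tate weight $-1$.

\subsection{Statements}
We first define the motives and list their properties. The rest of the section contains the proofs. Other geometric models of hypergeometric motives can be found in \cite{BCM, KV}.

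\begin{definition}
A \emph{parameter} modulo $d$ is a tuple $(\alpha_1,\dots,\alpha_n;\beta_1,\dots,\beta_n)$ of elements of $\Z/d\Z$ with $\alpha_i\ne\beta_j$ for all $i,j$. We normalise it by a translation so that $\alpha_n=0$. It is \emph{separated} if, for every $s\in(\Z/d\Z)^\times$, the sets $\{s\alpha_i/d\}$ and $\{s\beta_j/d\}$ lie in disjoint arcs of $\R/\Z$.
\end{definition}

\begin{num}
Let $G\subset\Gm^n$ be the torus $u_1\cdots u_n=1$. Its cocharacter lattice is $\{a\in\Z^n:\sum a_i=0\}$. Choose a smooth projective fan refining the fan cut out by the hyperplanes $a_i=0$, and let $Z$ be the corresponding toric scheme over $T$. Each $u_i$ extends to a morphism $Z\to\PP^1$. Put $x_i=u_i^d$ for $i<n$ and $x_n=tu_n^d$. Let $C_i$ be the smooth projective plane curve $y_i^d=1-x_i$, regarded as a cover of the $u_i$-line. Define
\[
f:Y=Z\times_{(\PP^1)^n}(C_1\times\dots\times C_n)\longrightarrow T.
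\]
The group $H=G[d]\times\mu_d^n$ acts on $Y$ by scaling the $u_i$ and the $y_i$. A parameter gives the character
\[
\chi\big((\zeta_i),(\eta_i)\big)=\prod_i\zeta_i^{\alpha_i}\eta_i^{\beta_i-\alpha_i}
\]
of $H$. Let $M$ be the $\chi$-part of the relative cohomology of $Y$ in degree $n-1$. Its realisations are the sheaves $M_\lambda=(R^{n-1}f_*K_\lambda)^\chi$ on $T[1/\ell]$ and, for each embedding of the base ring in $\CC$, a local system $M_B$ of $K$-vector spaces on $\CC\setminus\{0,1\}$.

Let $\gamma$ be a positively oriented simple loop around $0$, based at $-1$ and otherwise inside the open unit disc. Let $\gamma'$ be its image under $t\mapsto1/\bar t$. These two loops generate $\pi_1(\CC\setminus\{0,1\},-1)$. The loop $\gamma'^{-1}$ goes around $\infty$, and $\gamma^{-1}\gamma'$ goes around $1$.
\end{num}

\begin{prop}\label{basic_prop}
The morphism $f$ is smooth and projective. For every parameter the following hold.
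\begin{enumerate}[(1)]
\item The sheaf $M_\lambda$ is lisse of rank $n$, and it is absolutely irreducible on each geometric fibre of $T[1/\ell]$ over $\OO[1/\ell]$. Its Frobenius polynomials lie in $K[X]$ and are independent of $\lambda$. Their roots are algebraic integers and Weil numbers of weight $n-1$.
\item For each embedding of the base ring in $\CC$, there are a primitive $d$th root of unity $\xi\in K$ and a basis of $M_{B,-1}$ in which $\gamma$ and $\gamma'$ act by the companion matrices $A$ and $B$ of
\[
P_A=\prod_i(X-\xi^{\alpha_i}),\qquad P_B=\prod_j(X-\xi^{\beta_j}).
\]
\item The group $\langle A,B\rangle$ is absolutely irreducible modulo every $\lambda$. Hence $\OO_\lambda^n$ is its only stable lattice up to scaling, and $M_\lambda$ gives a representation $\rho_\lambda:\pi_1(T[1/\ell])\to\GL_n(\OO_\lambda)$.
\end{enumerate}
\end{prop}

\begin{definition}
Let $x$ be a closed point of $T$ with residue field $\F_q$ of characteristic $p$, and let $\val$ be a $p$-adic valuation of $\Qbar$. The \emph{slopes} at $x$ are the numbers $\val(z)/\val(q)$, where $z$ runs over the Frobenius eigenvalues of $M$ at $x$. We call $x$ \emph{ordinary} if the slopes are $0,1,\dots,n-1$ for every such $\val$.
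\end{definition}

\begin{prop}\label{separated_prop}
For a separated parameter the following hold.
\begin{enumerate}[(1)]
\item For every embedding $K\to\CC$, the Hodge degrees of $M_B\otimes_K\CC$ are $0,1,\dots,n-1$, each with multiplicity one.
\item In each closed fibre of $T\to\Spec\OO$, all but finitely many closed points are ordinary.
\item The character $\det\rho_\lambda\cdot\chi_{cyc}^{n(n-1)/2}$ takes values in the roots of unity of $K$.
\item Let $L/\Q_\ell$ be finite, and let $t\in T(\OO_L)$ reduce to an ordinary point. Then $M_{\lambda,t}$ is crystalline and ordinary, with labelled Hodge--Tate weights $0,1,\dots,n-1$.
\end{enumerate}
\end{prop}

\begin{prop}\label{local_prop}
Let $p\nmid d\ell$, let $L/\Q_p$ be a finite extension containing $K$, and let $t\in L^\times$ satisfy $|t|\ne1$. Then $WD(M_{\lambda,t})$ is pure of weight $n-1$. The sizes of the Jordan blocks of its monodromy operator are the multiplicities of the $\alpha_i$ if $|t|<1$, and the multiplicities of the $\beta_j$ if $|t|>1$.
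\end{prop}

\begin{definition}\label{types_def}
Let $\mathbf m=(m_1\ge m_2\ge\cdots)$ and $\mathbf n=(n_1\ge\dots\ge n_r)$ be distinct partitions of $n$. The pair $(\mathbf m,\mathbf n)$ is \emph{admissible} if $\mathbf m=(n)$, or if both partitions have exactly two parts. It is \emph{$\ell$-admissible} if in addition some part of $\mathbf m$ or of $\mathbf n$ is prime to $\ell$. We write $N_{\mathbf m}$ for a nilpotent matrix of Jordan type $\mathbf m$.

Let $e>1$ be an integer all of whose prime factors exceed $2n^2$. Write $x^{[m]}$ for $x$ repeated $m$ times. We use three types of parameters.
\begin{enumerate}
\item[(I)] For an admissible pair with $\mathbf m=(n)$, take $d=e$ and
\[(0^{[n]};\ 1^{[n_1]},2^{[n_2]},\dots,r^{[n_r]}).\]
\item[(II)] For an admissible pair of partitions with two parts, take $d=e$ and
\[(1^{[m_1]},0^{[m_2]};\ (n+1)^{[n_1]},(-n)^{[n_2]}).\]
\item[(III)] Take $d=2e$ and
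\[(2,0^{[n-1]};\ e+2,e^{[n-1]}).\]
\end{enumerate}
\end{definition}

\begin{num}
All three types are separated. For type I this is clear. For types II and III, the $\alpha_i$ take two values $a,a'$ and the $\beta_j$ take two values $b,b'$, and $a+a'=b+b'$. This relation survives multiplication by $s$. It says that the two chords of the circle joining these pairs are parallel, so they do not cross.
\end{num}

\begin{prop}\label{big_prop}
Take a parameter of type I, II or III, and a prime $\lambda$ of $\OO$ such that $-1$ is not a power of $\ell$ modulo $e$. In types I and II, assume that the pair of partitions is $\ell$-admissible. Then the image of $\langle A,B\rangle$ in $\GL_n(k_\lambda)$ contains $\SL_n(k_\lambda)$.
\end{prop}

\begin{num}
Let $K^+$ be the maximal totally real subfield of $K$, where now $d>2$. Let $T^+$ be the norm one torus of $K/K^+$ with its identity removed. Then $T^+_K=T_K$ and $-1\in T^+(K^+)$. We use the point $-1$ to regard $G_{K^+}$ as a subgroup of $\pi_1(T^+)$. Put $J=\diag(1,-1,1,-1,\dots)$.
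\end{num}

\begin{prop}\label{real_prop}
Take a parameter of type III and $\lambda$ as in Proposition \ref{big_prop}. The projectivisation of $\rho_\lambda|_{\pi_1(T_K)}$ extends to a continuous homomorphism
\[
P_\lambda:\pi_1(T^+)\to\PGL_n(\OO_\lambda).
\]
It sends every complex conjugation in $G_{K^+}$ to a $\PGL_n(\OO_\lambda)$-conjugate of $J$.
\end{prop}

\subsection{The Cohomology of the Family}

\begin{proof}[Proof of Proposition \ref{basic_prop}]
Let $O$ be a torus orbit in a geometric fibre of $Z$. On $O$, the function $u_i$ is identically $0$, identically $\infty$ or invertible, according as $a_i$ is positive, negative or zero on the relative interior of the cone of $O$. Since $\sum a_i=0$, both $0$ and $\infty$ occur on every boundary orbit.

For $z\in O$ let $I=\{i:x_i(z)=1\}$. This is a proper subset of $\{1,\dots,n\}$. On the open orbit this holds because $\prod x_i=t\ne1$. So the $u_i$ with $i\in I$ are part of a basis of the character lattice of $G$, and hence of that of $O$. The $dx_i$ with $i\in I$ are therefore independent at $z$. The cover $C_i\to\PP^1$ is \'etale away from $x_i=1$, including at $0$ and $\infty$. Thus, \'etale locally near $z$, the scheme $Y$ is obtained from $Z$ by taking $d$th roots of some members of a coordinate system. So $f$ is smooth. It is projective because $Y\to Z$ is finite.

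Next we show that the boundary does not contribute to the $\chi$-part of the cohomology. Let $O$ be a boundary orbit and $Y_O$ its preimage in $Y$. Choose $i,j$ with $u_i=0$ and $u_j=\infty$ on $O$. Let $\zeta\in\Gm$ act on $O$ through the cocharacter which multiplies $u_j$ by $\zeta$ and $u_i$ by $\zeta^{-1}$. The map $O\to(\PP^1)^n$ is invariant, so $\Gm$ acts on $Y_O$ through the first factor of the fibre product. For $\zeta\in\mu_d$, this is the action of the element $h\in H$ with $\zeta_j=\eta_j=\zeta$, $\zeta_i=\zeta^{-1}$ and all other entries $1$. Indeed $h$ fixes the points of $C_j$ above $\infty$ and the points of $C_i$ above $0$. A connected group acts trivially on compactly supported cohomology \cite[Corollary 6.5]{DL}. On the other hand $\chi(h)=\zeta^{\beta_j-\alpha_i}\ne1$ for primitive $\zeta$. Hence $H^*_c(Y_O,K_\lambda)^\chi=0$.

The preimage of the open orbit has quotient $\{x\in\Gm^n:\prod x_i=t\}$ by $H$. It follows that $(Rf_*K_\lambda)^\chi$ is the multiplicative convolution with compact supports of the $n$ sheaves
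\begin{equation}\label{kummer}
\mathcal L_{\alpha_i}(x)\otimes\mathcal L_{\beta_i-\alpha_i}(1-x),
\end{equation}
extended by zero at $x=1$. Here $\mathcal L_a$ is the Kummer sheaf of the character $\zeta\mapsto\zeta^a$ of $\mu_d$, and we have used $\alpha_n=0$.

In positive characteristic, Katz \cite[Theorem 8.4.2]{Katz} shows that this convolution is concentrated in degree $n-1$, where it is lisse of rank $n$ away from $0,1,\infty$, geometrically irreducible and tame. The characters of inertia at $0$ are those of the $\mathcal L_{\alpha_i}$, the characters at $\infty$ are those of the $\mathcal L_{\beta_j}$, and the local monodromy at $1$ is a pseudoreflection. The sheaves $R^if_*K_\lambda$ are lisse on $T[1/\ell]$. By Abhyankar's lemma the local monodromy is then the same in characteristic $0$ (compare \cite[\S8.17]{Katz}).

So $\gamma$ and $\gamma'$ act by operators whose difference has rank one and whose characteristic polynomials are the coprime polynomials $P_A$ and $P_B$. By Levelt's theorem \cite[Theorem 3.5]{BH}, such a pair is conjugate to the pair of companion matrices. This proves (2). The assertions on Frobenius in (1) follow from the trace formula and the Weil conjectures.

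The polynomials $P_A$ and $P_B$ stay coprime modulo $\lambda$. If $U\subset\overline k_\lambda^{\,n}$ is stable under $A$ and $B$, then $A=B$ on $U$ or on $\overline k_\lambda^{\,n}/U$, because $A-B$ has rank one. So $U$ is zero or everything. This proves (3), since the compact group $\pi_1(T[1/\ell])$ stabilises some lattice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{separated_prop}(1)]
The local system $M_B\otimes_K\CC$ is hypergeometric with exponents $s\alpha_i/d$ and $s\beta_j/d$, for some unit $s$. Walk once around the circle, stepping up at each $s\alpha_i/d$ and down at each $s\beta_j/d$. A polarisable complex variation of Hodge structure on this local system is unique up to a shift. By \cite[Theorem 1]{Fed}, its Hodge number $h^p$ is, up to that shift, the number of downward steps which end at height $p$.

For a separated parameter the $n$ downward steps are consecutive, so there are $n$ distinct Hodge degrees. They lie between $0$ and $n-1$, because $M$ is part of $H^{n-1}$ of a smooth projective family.
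\end{proof}

\subsection{The Geometric Monodromy}
We need big monodromy at a given prime $\ell$, which may be small. The next lemma is in the spirit of Wagner's classification \cite{Wag} of groups generated by homologies, and we give a direct proof.

For a vector $v$ and a linear form $\phi$, write $v\otimes\phi$ for the map $w\mapsto\phi(w)v$. A \emph{root group} is a group $1+k\,v\otimes\phi$ with $v,\phi\ne0$ and $\phi(v)=0$. We use McLaughlin's theorem \cite{McL}: if $k\ne\F_2$, an irreducible subgroup of $\SL_n(k)$ generated by root groups is $\SL_n(k)$ or a conjugate of $\Sp_n(k)$.

\begin{lemma}\label{group_lemma}
Let $k$ be a finite field of characteristic $\ell$, and let $\Gamma\subset\GL_n(k)$ be irreducible and primitive. Suppose that $\Gamma$ contains an element $g$ conjugate to $\diag(\delta,1,\dots,1)$, where $\delta$ has odd order greater than $5$ and $k=\F_\ell(\delta+\delta^{-1})$. Then $\Gamma\supset\SL_n(k)$.
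\end{lemma}

\begin{proof}
A normal subgroup of $\Gamma$ which contains a pseudoreflection is irreducible. Indeed, it acts isotypically by Clifford's theorem and primitivity, and the pseudoreflection forces multiplicity one.

In particular the $\Gamma$-conjugates of $g$ generate an irreducible group, so one of them, $g'$, does not commute with $g$. Write
\[
g=1+(\delta-1)v\otimes\phi,\qquad g'=1+(\delta-1)v'\otimes\phi',\qquad\phi(v)=\phi'(v')=1.
\]
We claim that $\langle g,g'\rangle$ contains a root group.

Suppose first that $\phi(v')\phi'(v)\ne1$. Then $W=kv\oplus kv'$ has the complement $\ker\phi\cap\ker\phi'$, and $\langle g,g'\rangle\subset\GL(W)$. If $g$ and $g'$ share an eigenline in $W$, their commutator is a non-trivial element of a root group on which $g$ acts by $\delta^{\pm1}$. Since $k=\F_\ell[\delta]$, we get the whole root group.

If they share no eigenline, apply Dickson's classification to the image of $\langle g,g'\rangle$ in $\PGL(W)$. This image has no fixed point on $\PP^1(\overline k)$, and it is generated by elements of odd order greater than $5$. So it is conjugate over $\overline k$ to $\PSL_2(k_0)$ or $\PGL_2(k_0)$ for a finite field $k_0$. This field contains $\operatorname{tr}(g|_W)^2/\det(g|_W)=\delta+\delta^{-1}+2$, so $k_0=k$. Taking commutators gives $\langle g,g'\rangle\supset\SL(W)$.

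Suppose now that $\phi(v')\phi'(v)=1$. After rescaling, $v'=v+u$ and $\phi'=\phi+\psi$ with $\phi(u)=\psi(v)=\psi(u)=0$. The operators
\[
h(x,y,z)=1+x\,u\otimes\phi+y\,v\otimes\psi+z\,u\otimes\psi
\]
form a group in which $(x,y)$ is additive. We have $g^{-1}g'=h(\delta-1,1-\delta^{-1},\delta-1)$, and conjugation by $g$ multiplies $(x,y)$ by $(\delta^{-1},\delta)$. The subring of $k\times k$ generated by $(\delta^{-1},\delta)$ contains the diagonal element $\delta+\delta^{-1}$. It therefore contains the whole diagonal, and so it is $k\times k$. Hence, for every $(x,y)$, the group $\langle g,g'\rangle$ contains some $h(x,y,z)$. If $u=0$ or $\psi=0$, these elements form a root group; note that $u$ and $\psi$ are not both zero, as $g\ne g'$. Otherwise their commutators fill out $1+k\,u\otimes\psi$. This proves the claim.

The root groups contained in $\Gamma$ generate a normal subgroup, which is irreducible by the first paragraph. So it is $\SL_n(k)$, or else $n\ge4$ and it is symplectic. In the second case $g$ would be a symplectic similitude, which its eigenvalues $\delta,1,\dots,1$ do not allow.
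\end{proof}

\begin{proof}[Proof of Proposition \ref{big_prop}]
Put $k=k_\lambda$, and let $\Gamma\subset\GL_n(k)$ be the image of $\langle A,B\rangle$. Let $R=A^{-1}B$, which is a pseudoreflection. Since $-1$ is not a power of $\ell$ modulo $e$, every $\delta\in k^\times$ of order $e$ satisfies $k=\F_\ell(\delta+\delta^{-1})$.

We first find the element $g$. In types I and II we have $\det R=\xi^\kappa$, where
\[
\kappa=\sum_jjn_j\qquad\text{and}\qquad\kappa=n(n_1-n_2)+(n_1-m_1)
\]
respectively. In both cases $0<|\kappa|\le n^2$; in the second this uses $\mathbf m\ne\mathbf n$. So $\xi^\kappa$ has order $e$, and we take $g=R$. In type III we take $g$ to be the semisimple part of $A$, which is a power of $A$.

It remains to prove that $\Gamma$ is primitive. The ratio of two roots of $P_A$ is an $e$th root of unity, and $e$ is prime to $n!$. The same holds for $P_B$. Therefore:
\begin{itemize}
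\item[$(*)$] if $X^m-c$ divides $P_A$ or $P_B$ in $\overline k[X]$, then $m$ is a power of $\ell$.
\end{itemize}
Suppose that $\Gamma$ permutes the summands of $k^n=V_1\oplus\dots\oplus V_m$, with $m>1$. It does so transitively, because it is irreducible.

If $R$ stabilises every $V_i$, then $A$ and $B$ induce the same $m$-cycle, so $P_A,P_B\in k[X^m]$. By $(*)$ both are $\ell$th powers. This contradicts $\ell$-admissibility in types I and II, and the existence of a simple root in type III.

So $R$ moves some $V_i$. In types I and II this is impossible, as $R$ has order $e$. In type III it forces the $V_i$ to be lines and $R$ to induce a transposition, because $R-1$ has rank one. Each cycle of $A$ on these lines contributes a factor $X^{m'}-c$ to $P_A$, and by $(*)$ this factor has a single root. Different cycles give different roots, since the eigenspaces of a companion matrix are lines. So $A$ has exactly two cycles. The same is true of $B$, and then $A^{-1}B$ is an even permutation. This is a contradiction, so Lemma \ref{group_lemma} applies.
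\end{proof}

\begin{corollary}\label{families_cor}
Parameters of types I, II and III satisfy (BM) and (R). For every nilpotent $n\times n$ matrix $N$, the pullback of a family of type I along $t\mapsto t^d$ or $t\mapsto t^{-d}$ satisfies (BM), (R) and (UM).
\end{corollary}

\begin{proof}
Let $\mathcal G$ be the intersection of $\SL_n$ with the Zariski closure of $\langle A,B\rangle$ in $\GL_{n,\OO}$. By Proposition \ref{big_prop}, $\mathcal G(k_\lambda)=\SL_n(\F_\ell)$ for all $\ell\equiv1\pmod d$. Counting points shows that $\mathcal G_K$ has dimension $n^2-1$, which gives (BM). Property (R) is Proposition \ref{separated_prop}(1). Both are preserved by finite pullback.

If $N$ has type $\mathbf n\ne(n)$, use the pair $((n),\mathbf n)$. Then $B^{-d}$ is unipotent of type $\mathbf n$. If $N$ has type $(n)$, use any parameter of type I and the matrix $A^d$.
\end{proof}

\subsection{The Arithmetic Monodromy}

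\begin{lemma}\label{unit_lemma}
Take a separated parameter, a closed fibre of $T\to\Spec\OO$ of characteristic $p$, and a valuation $\val$ of $\Qbar$ with $\val(p)=1$. Then $0$ is a slope at some closed point of this fibre.
\end{lemma}

\begin{proof}
Let $\F_q$, with $q=p^m>d+1$, be an extension of the residue field of $\OO$. Let $\omega$ be a Teichm\"uller character of $\F_q^\times$ for $\val$. For $y\in\frac1{q-1}\Z/\Z$ put $\chi_y=\omega^{-(q-1)y}$. By \eqref{kummer}, the trace of Frobenius at $t\in\F_q\setminus\{0,1\}$ is $(-1)^{n-1}S(t)$, where
\[
S(t)=\sum_{x_1\cdots x_n=t}\ \prod_i\chi_{a_i}(x_i)\chi_{b_i-a_i}(1-x_i)
\]
and $a_i=s\alpha_i/d$, $b_i=s\beta_i/d$ for some unit $s$. Define $S(1)$ by the same formula. The Mellin transform of $S$ is a product of Jacobi sums:
\[
\widehat S(y)=\sum_{t\in\F_q^\times}S(t)\chi_{-y}(t)=\prod_i\ \sum_{x\ne0,1}\chi_{a_i-y}(x)\chi_{b_i-a_i}(1-x).
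\]
The $i$th factor is $\pm1$ if $y=b_i$. Otherwise, by Stickelberger's theorem, its valuation is
\[
\sum_{j=0}^{m-1}\big(\{p^j(a_i-y)\}+\{p^j(b_i-a_i)\}-\{p^j(b_i-y)\}\big),
\]
where braces denote fractional parts. Write $[b,a]$ for the closed arc of $\R/\Z$ running from $b$ to $a$ in the positive direction. We conclude that $\widehat S(y)$ is a unit if and only if
\begin{equation}\label{arcs}
p^jy\in[p^jb_i,p^ja_i]\qquad\text{for all }i,j.
\end{equation}

This fails for $y=a_1+\frac1{q-1}$. We show that it holds for some $y$. As the parameter is separated, for each $j$ one of the arcs $[p^jb_i,p^ja_{i'}]$ is contained in all the others. Call it $I_j$, and note that $I_m=I_0$. Multiplication by $p$ turns $I_j$ into a positively oriented path from some $p^{j+1}b_i$ to some $p^{j+1}a_{i'}$. This path runs through $I_{j+1}$. So there is a continuous map $\sigma_j:I_{j+1}\to I_j$ with $p\sigma_j(y)=y$. The composite $\sigma_0\cdots\sigma_{m-1}:I_0\to I_0$ has a fixed point $y$. It satisfies $qy=y$ and \eqref{arcs}.

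If no $S(t)$ with $t\ne1$ were a unit, then every $\widehat S(y)$ would be congruent to $S(1)$. But $\widehat S$ takes both unit and non-unit values. So some trace is a unit, and then so is some eigenvalue.
\end{proof}

\begin{proof}[Proof of Proposition \ref{separated_prop}(2)--(4)]
We recall \cite[Theorem 1.3.3]{DK}. Take an indecomposable lisse sheaf with algebraic Frobenius eigenvalues on a smooth irreducible curve over a finite field, and fix $\val$. Then all but finitely many closed points have the same slopes $s_1\le\dots\le s_n$, and $s_{i+1}-s_i\le1$. The Newton polygon at any closed point lies on or above this generic one and has the same endpoints.

By Lemma \ref{unit_lemma} we have $s_1\le0$, and hence $s_i\le i-1$. The same holds for the generic slopes $s_i'$ attached to the complex conjugate of $\val$. Purity gives $\sum s_i+\sum s'_i=n(n-1)$. So $s_i=i-1$ for all $i$. The slopes depend only on $\val|_K$, for which there are finitely many choices. This proves (2).

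Let $\theta$ be the character in (3). At an ordinary point, its value on Frobenius is an element of $K$ which is a unit at all finite places and has absolute value $1$ at all infinite places. So this value is a root of unity. By the Chebotarev theorem on each closed fibre, the same holds at every closed point. The Chebotarev theorem on $T[1/\ell]$ now gives (3).

In (4), the scheme $Y_t$ is smooth and projective over $\OO_L$, so $M_{\lambda,t}$ is crystalline. Its labelled Hodge--Tate weights are the Hodge degrees of the eigenspaces for the Galois conjugates of $\chi$. By (1) these are $0,\dots,n-1$. By \cite[Theorem 2]{KM}, applied to the elements of $H$ composed with powers of Frobenius, the linearised crystalline Frobenius on the $\chi$-part has the characteristic polynomial of Proposition \ref{basic_prop}(1). Its slopes are therefore $0,\dots,n-1$ as well. A crystalline representation with these weights and slopes is ordinary \cite[Lemma 2.32]{Ger}.
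\end{proof}

\begin{proof}[Proof of Proposition \ref{local_prop}]
Let $z$ be the coordinate $t$ or $1/t$, chosen so that its value $z_0$ at our point has $|z_0|<1$. Pull $M_\lambda$ back to $U=\Spec\OO_L[[z]][1/z]$, and let $k_L$ be the residue field of $L$. By Abhyankar's lemma, $\pi_1(U)$ is an extension of $G_{k_L}$ by $\prod_{p'\ne p}\Z_{p'}(1)$, and it is identified with the tame quotient of $G_{k_L((z))}$.

By Deligne \cite[Th\'eor\`eme 1.8.4]{Del}, the resulting representation of $G_{k_L((z))}$ is pure of weight $n-1$. By Proposition \ref{basic_prop}(2), its monodromy operator has the stated Jordan type. The map $G_L\to\pi_1(U)$ given by $z\mapsto z_0$ induces the identity on $G_{k_L}$, and it multiplies tame inertia by the positive integer $\operatorname{ord}_L(z_0)$. So it takes Frobenius lifts to Frobenius lifts, and it scales the monodromy operator by a non-zero constant. Both assertions follow.
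\end{proof}

\subsection{Descent to the Real Subfield}

\begin{proof}[Proof of Proposition \ref{real_prop}]
In type III we have $P_B(X)=(-1)^nP_A(-X)$. View $A$ and $B$ as multiplication by $X$ on polynomials of degree less than $n$, modulo $P_A$ and $P_B$ respectively. Then $J$ is the substitution $X\mapsto-X$, and so
\[
JAJ^{-1}=-B,\qquad JBJ^{-1}=-A.
\]

Let $\Delta$ be the geometric fundamental group, and let $P$ be the projectivisation of $\rho_\lambda$. The group $P(\Delta)$ has trivial centraliser in $\PGL_n(\overline K_\lambda)$. Indeed, a lift of a centralising element commutes with the commutator subgroup of $\rho_\lambda(\Delta)$, which is absolutely irreducible by Proposition \ref{big_prop}.

Fix an embedding $\overline K\to\CC$. Let $c\in G_{K^+}$ be the corresponding complex conjugation, and use the corresponding basis from Proposition \ref{basic_prop}(2). We have $\pi_1(T^+)=\pi_1(T_K)\rtimes\langle c\rangle$. Complex conjugation acts on $T^+(\CC)$ by $t\mapsto1/\bar t$, so $c$ interchanges $\gamma$ and $\gamma'$. Hence the two homomorphisms
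\[
g\mapsto P(cgc^{-1}),\qquad g\mapsto JP(g)J^{-1}
\]
on $\pi_1(T_K)$ agree on $\Delta$. As $\Delta$ is normal and its image has trivial centraliser, they agree everywhere. So $c\mapsto J$ defines an extension $P_\lambda$ of $P$.

Let $c'$ be the complex conjugation attached to another embedding. By Proposition \ref{basic_prop}(3), the basis attached to this embedding spans the same lattice, after scaling. In that basis, $P_\lambda(c')$ and $J$ induce the same automorphism of $P(\Delta)$. So they are equal.
\end{proof}

\section{Applications to Galois Representations}

\subsection{Preliminaries}
We write $\rec^T(\Pi_w)=\rec(\Pi_w|\det|^{(1-n)/2})$, and we use $\iota$ to regard all Weil--Deligne representations as complex. Such a representation is \emph{pure} of weight $a$ if Frobenius acts on the $i$th graded piece of the monodromy filtration by Weil numbers of weight $a+i$. Purity and the Jordan type of the monodromy operator can be checked after a finite extension of the base field. They are not changed by a twist of finite order.

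\begin{lemma}\label{lgc_lemma}
Let $F$ be CM or totally real, let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$ of weight $0$, and let $w$ be a finite place of $F$.
\begin{enumerate}[(1)]
\item If $w\nmid\ell$ and $WD(r_\iota(\Pi)|_{G_{F_w}})$ is pure, then its Frobenius semisimplification is $\rec^T(\Pi_w)$.
\item Let $w\mid\ell$. Suppose that over some finite extension of $F_w$, the representation $\iota^{-1}\rec^T(\Pi_w)$ is unramified, with zero monodromy and slopes $0,\dots,n-1$. Then $\Pi$ is $\iota$-ordinary at $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is proved in \cite[\S3.1]{AC}. The two representations have the same semisimplification by \cite{Var}, both are generic, and a generic Frobenius semisimple representation is determined by its semisimplification.

In (2), the decomposition by slopes is stable under the whole Weil group of $F_w$. So $\rec^T(\Pi_w)$ is a sum of characters of slopes $0,\dots,n-1$. As $\Pi_w$ is generic, it is the corresponding principal series. This is the criterion for ordinarity in weight $0$; see \cite[Lemma 2.5]{Tho}.
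\end{proof}

\begin{theorem}[{\cite[Theorem 6.1.2]{ten}}]\label{lifting_thm}
Let $F$ be a CM field, $\ell>n$ a prime, and $\rho:G_F\to\GL_n(\Qbar_\ell)$ a continuous representation unramified almost everywhere. Assume the following.
\begin{enumerate}[(1)]
\item At each place above $\ell$, the representation $\rho$ is potentially semistable and ordinary, with labelled Hodge--Tate weights $0,\dots,n-1$.
\item The reduction $\rhobar$ is absolutely irreducible and decomposed generic, $\rhobar(G_{F(\mu_\ell)})$ is enormous, and $\rhobar(\sigma)$ is scalar for some $\sigma\in G_F\setminus G_{F(\mu_\ell)}$.
\item We have $\rhobar\cong\overline{r_\iota(\pi)}$ for some $\iota$-ordinary cohomological cuspidal $\pi$.
\end{enumerate}
Then $\rho\cong r_\iota(\Pi)$ for a cuspidal $\Pi$ of weight $0$.
\end{theorem}

\begin{lemma}\label{seed_lemma}
Let $E/\Q$ be an elliptic curve without complex multiplication, and write $r_{E,p}=H^1(E_{\Qbar},\Z_p)$. Let $\ell'>3n+1$ be a prime of good ordinary reduction. Let $F$ be a CM field contained in a Galois number field $L'$ with
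\[
\overline r_{E,3}(G_{L'})\supset\SL_2(\F_3),\qquad\overline r_{E,\ell'}(G_{L'})=\GL_2(\F_{\ell'}).
\]
Then $\Sym^{n-1}\overline r_{E,\ell'}|_{G_F}$ satisfies (2) and (3) of Theorem \ref{lifting_thm}, for any $\iota':\Qbar_{\ell'}\cong\CC$.
\end{lemma}

\begin{proof}
The representation $\overline r_{E,3}$ is absolutely irreducible over $F^+(\mu_3)$, so $E$ is modular over $F^+$ by \cite[Theorem 3]{FLHS}. By \cite{NT}, the symmetric powers of a non-CM Hilbert cusp form of weight $2$ are cuspidal automorphic. Quadratic base change \cite{ACl} then gives a $\pi$ of weight $0$ with $r_{\iota'}(\pi)\cong\Sym^{n-1}r_{E,\ell'}|_{G_F}$. It is cuspidal because this representation is irreducible, and it is ordinary by Lemma \ref{lgc_lemma}(2). This proves (3).

The image over $F(\mu_{\ell'})$ is enormous, and so absolutely irreducible, by \cite[Lemma 7.1.6(2)]{ten}. Let $g$ generate $\F_{\ell'}^\times$. For $\sigma$ take an element of $G_{L'}$ which maps to the scalar $g$. Finally, choose a large prime $q$ which splits completely in $L'$ and has Frobenius conjugate to $\diag(g^{n+1},g^n)$. The ratios of the eigenvalues on $\Sym^{n-1}$ are $g^j$ with $|j|<n$, whereas $q\equiv g^{2n+1}$. No ratio equals $q$, so the representation is decomposed generic.
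\end{proof}

\begin{theorem}[{Moret-Bailly, see \cite[Proposition 2.1]{HSBT}}]\label{mb_thm}
Let $\mathcal X/\Q$ be a smooth geometrically connected variety and $L''$ a Galois number field. Let $\Sigma_1$ and $\Sigma$ be disjoint finite sets of places of $\Q$, with $\infty\in\Sigma_1$. Suppose given non-empty open sets $\Omega_p\subset\mathcal X(\Q_p)$ for $p\in\Sigma_1$, and non-empty open $G_{\Q_p}$-stable sets $\Omega_p\subset\mathcal X(\Qbar_p)$ for $p\in\Sigma$. Then there is a Galois number field $F_1$, linearly disjoint from $L''$ and totally split at $\Sigma_1$, and a point of $\mathcal X(F_1)$ which lies in $\Omega_p$ at every place above each $p\in\Sigma_1\cup\Sigma$.
\end{theorem}

\subsection{The Potential Automorphy Theorem}

\begin{theorem}\label{main_thm}
Let $n\ge2$. Suppose given
\begin{itemize}
\item a prime $\ell$ and an isomorphism $\iota:\Qbar_\ell\cong\CC$,
\item a number field $F$ and a finite extension $F^{avoid}/F$,
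\item a continuous semisimple representation $\rhobar:G_F\to\GL_n(\overline\F_\ell)$,
\item a finite set $S$ of finite places of $F$, and a nilpotent $n\times n$ matrix $N_v$ for each $v\in S$.
\end{itemize}
Assume that one of the following holds.
\begin{enumerate}
\item[(CM)] The field $F$ is CM, and there is an $\ell$-admissible pair $(\mathbf m,\mathbf n)$ such that each $N_v$ is conjugate to $0$, $N_{\mathbf m}$ or $N_{\mathbf n}$.
\item[(TR)] The field $F$ is totally real, $\ell$ is odd, $\rhobar$ is odd, no place of $S$ divides $2$, and each $N_v$ is conjugate to $0$ or $N_{(n-1,1)}$.
\end{enumerate}
Then there is a Galois number field $F_2$, linearly disjoint from $F^{avoid}$ over $\Q$, which is CM in the first case and totally real in the second. For $F'=FF_2$, there is a cuspidal automorphic representation $\Pi$ of $\GL_n(\A_{F'})$ of weight $0$ with the following properties.
\begin{enumerate}[(1)]
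\item $\overline{r_\iota(\Pi)}\cong\rhobar|_{G_{F'}}$.
\item If $w$ lies above $v\in S$, then $\rec^T(\Pi_w)$ is pure, with monodromy operator conjugate to $N_v$. If also $w\nmid\ell$, it is isomorphic to $WD(r_\iota(\Pi)|_{G_{F'_w}})^{F-ss}$.
\item $\Pi$ is $\iota$-ordinary at every $w\mid\ell$, except possibly those above a place $v\in S$ with $N_v\ne0$.
\item The image of $r_\iota(\Pi)$ is Zariski dense in $\GL_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $F^{avoid}$ is Galois over $\Q$.

\medskip\noindent\emph{Step 1: the family.}
Let $k_0$ be a finite field over which $\rhobar$ is defined. Let $k_1$ be a finite extension in which every element of $k_0$ is an $n$th power. Choose a large multiple $h_1$ of $[k_1:\F_\ell]$ and a large odd number $h_2\ne h_1$. By Zsigmondy's theorem there are primes $e_1,e_2$ such that $\ell$ has order $h_i$ modulo $e_i$. Since $e_i>h_i$, we can arrange that both primes exceed $2n^2$, all primes below $S$, and all primes ramified in $F^{avoid}$. Put $e=e_1e_2$. Then $-1$ is not a power of $\ell$ modulo $e$, because $h_2$ is odd.

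In case (CM), take the parameter of type I or II attached to $(\mathbf m,\mathbf n)$, and put $K_0=K$ and $T_0=T_K$. In case (TR), take the parameter of type III, and put $K_0=K^+$ and $T_0=T^+$. In both cases $K\cap F^{avoid}=\Q$, and $d$ is prime to $\ell$ and to $S$. Put
\[
L_0=FK_0,\qquad L=F^{avoid}K.
\]
Let $\lambda$ be the prime of $\OO$ given by $\iota^{-1}$, and let $k=k_\lambda\subset\overline\F_\ell$. Then $k\supset k_1$. Since $e$ is prime to $n$, the group $k^{\times n}$ contains the reductions of all roots of unity of $K$, as well as $k_0^\times$.

\medskip\noindent\emph{Step 2: the auxiliary prime.}
By Hilbert irreducibility there is an elliptic curve $E/\Q$ without complex multiplication such that $\overline r_{E,3}(G_L)\supset\SL_2(\F_3)$. By theorems of Serre, $\overline r_{E,\ell'}(G_L)=\GL_2(\F_{\ell'})$ for all large $\ell'$, and the ordinary primes of $E$ have density one. Choose a prime $\ell'\equiv1\pmod{2dn}$ with both properties, which does not lie below $S$ and does not divide $|\GL_n(k)|$. Fix $\iota':\Qbar_{\ell'}\cong\CC$, and let $\lambda'$ be the corresponding prime of $\OO$. Its residue field is $k'=\F_{\ell'}$, and the roots of unity of $K$ reduce into $k'^{\times n}$.

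Let $\Sigma$ consist of $\ell$, $\ell'$ and the primes below $S$. Enlarge $S$ to the set of all places above $\Sigma$, and put $N_v=0$ at the new places.

\medskip\noindent\emph{Step 3: a connected cover.}
We work with projective representations, so that no condition on $\det\rhobar$ is needed. Reduce $\rho_\lambda$ and $\rho_{\lambda'}$, using Proposition \ref{real_prop} in case (TR). This gives
\[
\overline P:\pi_1(T_0)\to\PGL_n(k)\times\PGL_n(k').
\]
The pair $(\rhobar,\Sym^{n-1}\overline r_{E,\ell'})$ gives a homomorphism $\varrho$ from $G_{L_0}$ to the same group. Put $\mathcal G=\PSL_n(k)\times\PSL_n(k')$. The determinant identifies the quotient by $\mathcal G$ with $k^\times/k^{\times n}\times k'^\times/k'^{\times n}$.

In this quotient, both $\overline P$ and $\varrho$ equal $(1,\overline\chi_{cyc}^{-n(n-1)/2})$. For $\varrho$ this is clear. For $\overline P$ on $\pi_1(T_K)$ it follows from Proposition \ref{separated_prop}(3). In case (TR) it also holds at a complex conjugation, since $\det J=\pm1$ and $-1$ is an $n$th power in both fields. So the formula
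\[
\sigma\cdot g=\overline P(\sigma)\,g\,\varrho(\sigma)^{-1}
\]
defines an action of $\pi_1(T_{0,L_0})$ on the set $\mathcal G$. Let $X\to T_{0,L_0}$ be the corresponding finite \'etale cover. If a point $t$ of $T_0$ over an extension of $L_0$ lifts to $X$, then over that extension the specialisation of $\overline P$ at $t$ is conjugate to $\varrho$.

The geometric fundamental group maps into $\mathcal G$, and it maps onto each factor by Proposition \ref{big_prop}. The factors are simple groups of different orders, so it maps onto $\mathcal G$ by Goursat's lemma. Thus $X$ is geometrically connected, and so is $\mathcal X=\Res_{L_0/\Q}X$.

The set $\mathcal X(\R)$ is not empty. In case (CM) the field $L_0$ has no real place. In case (TR), let $c\in G_{L_0}$ be any complex conjugation. Both $\overline P(c)$ and $\varrho(c)$ are conjugate to $(J,J)$, by Proposition \ref{real_prop} and by oddness. The centraliser of $J$ contains all diagonal matrices, so $\overline P(c)$ and $\varrho(c)$ are conjugate by an element of $\mathcal G$. This element is a real point of $X$ above $-1$.

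\medskip\noindent\emph{Step 4: local conditions.}
Let $p\in\Sigma$. We have $\mathcal X(\Qbar_p)=\prod_\tau X_\tau(\Qbar_p)$, where $\tau$ runs over the embeddings $L_0\to\Qbar_p$. A point of $X_\tau(\Qbar_p)$, together with an extension of $\tau$ to $FK$, determines a coordinate $t\in\Qbar_p\setminus\{0,1\}$. In case (TR) the two extensions give $t$ and $1/t$. Let $v\in S$ be the place given by $\tau$. Define $\Omega_p$ by the following conditions, for all $\tau$.
\begin{itemize}
\item If $N_v=0$: for each extension of $\tau$, both $t$ and $1-t$ are units and the reduction is an ordinary point of $T$.
\item In case (CM), if $N_v\ne0$: $|t|<1$ when $N_v$ has type $\mathbf m$, and $|t|>1$ when it has type $\mathbf n$.
\item In case (TR), if $N_v\ne0$: $|t|\ne1$.
\end{itemize}
The set $\Omega_p$ is open and Galois stable. It is not empty, by Proposition \ref{separated_prop}(2).

To obtain (4) we add some split primes, following a standard device (compare \cite[Proposition 3.2]{Cal}). Let $\Gamma=\rho_\lambda(\pi_1(X_L))$. Its Zariski closure contains $\SL_n$ by Corollary \ref{families_cor}. Since $\Gamma$ is a compact $\ell$-adic Lie group, its Frattini subgroup $\Phi$ is open \cite[\S10.6]{Ser}. Spread $X$ out to a smooth model.

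Let $C$ be a conjugacy class of $\Gamma/\Phi$. Closed points with prime residue field have density one. So the Chebotarev theorem gives an arbitrarily large prime $q$ which splits in $L$, an embedding $\tau:L\to\Q_q$, and an $\F_q$-point of the model of $X_\tau$ with Frobenius in $C$. Let $\Omega_q\subset\mathcal X(\Q_q)$ consist of the points whose component at $\tau|_{L_0}$ reduces to this point. For large $q$ this open set is not empty, by Hensel's lemma and the Weil bounds. Choose such primes $q\notin\Sigma$, distinct for distinct classes. Let $\Sigma_1$ consist of them and $\infty$, and put $\Omega_\infty=\mathcal X(\R)$.

Apply Theorem \ref{mb_thm} with $L''=L(E[3\ell'])$. We obtain a totally real Galois field $F_1$ and a point of $X(L_0F_1)$. Put
\[
F_2=K_0F_1,\qquad F'=FF_2=L_0F_1,\qquad F^\sharp=F'K.
\]
We have $F_2\cap L=K_0$, so $F_2\cap F^{avoid}=\Q$. The field $F^\sharp$ is CM. It equals $F'$ in case (CM), and it is quadratic over $F'$ in case (TR).

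Let $t\in T_0(F')$ be the image of our point. Let $V$ and $V'$ be the representations $M_{\lambda,t}\otimes\Qbar_\ell$ and $M_{\lambda',t}\otimes\Qbar_{\ell'}$ of $G_{F^\sharp}$. The image of $G_{LF_1}$ in $\Gamma/\Phi$ meets every conjugacy class, so it is the whole group. Hence $G_{LF_1}$ maps onto $\Gamma$. As $\det V$ has infinite order, the image of $V$ is Zariski dense in $\GL_n$.

\medskip\noindent\emph{Step 5: automorphy over $F^\sharp$.}
By the construction of $X$, there is a character $\psi'$ of finite order such that $V'\otimes\psi'$ reduces to $\Sym^{n-1}\overline r_{E,\ell'}|_{G_{F^\sharp}}$. Proposition \ref{separated_prop}(4) gives hypothesis (1) of Theorem \ref{lifting_thm} for $V'\otimes\psi'$. Since $F_1$ is linearly disjoint from $L''$, Lemma \ref{seed_lemma} applies with $L'=LF_1$ and gives hypotheses (2) and (3).

After untwisting, $V'\cong r_{\iota'}(\Pi^\sharp)$ for a cuspidal $\Pi^\sharp$ of weight $0$ on $\GL_n(\A_{F^\sharp})$. The representations $V$ and $V'$ have the same Frobenius polynomials, and $V$ is irreducible. Hence also $V\cong r_\iota(\Pi^\sharp)$.

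\medskip\noindent\emph{Step 6: descent and twisting.}
In case (CM), put $\Pi_0=\Pi^\sharp$.

In case (TR), specialise $P_\lambda$ at $t$ to get a projective representation of $G_{F'}$. By Tate's theorem (see \cite{Pat}), it lifts to a continuous $W:G_{F'}\to\GL_n(\Qbar_\ell)$. Every continuous $\ell$-adic character is an $n$th power times a character of finite order. So after twisting $W$ we may assume that $\det W\cdot\chi_{cyc}^{n(n-1)/2}$ has finite order. Then $W|_{G_{F^\sharp}}=V\otimes\eta$, and $\eta$ has finite order by Proposition \ref{separated_prop}(3).

By strong multiplicity one, $\Pi^\sharp\otimes\eta$ is invariant under $\Gal(F^\sharp/F')$. By \cite[Chapter 3, Theorems 4.2 and 5.1]{ACl}, it is the base change, at all places, of a cuspidal representation $\Pi_0$ of $\GL_n(\A_{F'})$. This $\Pi_0$ has weight $0$. The representations $r_\iota(\Pi_0)$ and $W$ have the same irreducible restriction to $G_{F^\sharp}$, so they differ by at most a quadratic twist.

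In both cases, the construction of $X$ shows that $\overline{r_\iota(\Pi_0)}\cong\rhobar|_{G_{F'}}\otimes\overline\psi$ for a character $\overline\psi$. Let $\Pi$ be the twist of $\Pi_0$ by the Teichm\"uller lift of $\overline\psi^{-1}$. Then (1) holds. The restriction $r_\iota(\Pi)|_{G_{F^\sharp}}$ is a twist of $V$ by a character of finite order, so (4) holds.

\medskip\noindent\emph{Step 7: the local components.}
Let $w$ be a place of $F'$ above $v\in S$, and let $w^\sharp$ be a place of $F^\sharp$ above $w$. Choose one of $V$ and $V'$ whose coefficient prime is not below $w$. Its Weil--Deligne representation at $w^\sharp$ is pure, with monodromy operator conjugate to $N_v$. This follows from Proposition \ref{local_prop} if $N_v\ne0$, and from Proposition \ref{basic_prop}(1) if $N_v=0$. In the second case it is also unramified, with slopes $0,\dots,n-1$.

By Lemma \ref{lgc_lemma}(1), the same is true of $\rec^T(\Pi^\sharp_{w^\sharp})$. Up to a twist of finite order, this is the restriction of $\rec^T(\Pi_w)$. The first assertion of (2) follows, and Lemma \ref{lgc_lemma}(2) gives (3). If $w\nmid\ell$ we may choose $V$, and then $WD(r_\iota(\Pi)|_{G_{F'_w}})$ is pure. Lemma \ref{lgc_lemma}(1) gives the rest of (2).
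\end{proof}

\begin{remark}\label{special_case_rem}
Theorem \ref{intro_tr} is case (TR) with $S$ empty. To obtain Theorem \ref{intro_cm}, let $\mathbf n$ be the type of $N$. If $\mathbf n=(n)$, use the pair $((n),(1,\dots,1))$. If $\mathbf n\ne(n)$ has a part prime to $\ell$, use $((n),\mathbf n)$. In the remaining case $\mathbf n$ has two parts, both divisible by $\ell$, and we use $((n-1,1),\mathbf n)$. For $n\le3$, case (CM) allows any collection $(N_v)$.

If $F$ contains an imaginary quadratic field $F_0$, as it does in the theorem of \cite{AC}, then $F_2$ can be replaced by the totally real field $(F_0F_2)^+$ without changing $F'$.
\end{remark}

\begin{corollary}
Let $n\ge2$, let $p$ be a prime and let $N$ be any nilpotent $n\times n$ matrix. There are a CM field $F'$ and a cuspidal automorphic representation $\Pi$ of $\GL_n(\A_{F'})$ of weight $0$, not essentially conjugate self-dual, such that $\rec^T(\Pi_w)$ has monodromy operator conjugate to $N$ for all $w\mid p$.
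\end{corollary}

\begin{proof}
Take $F=\Q(i)$, $\ell>n$ and $\rhobar$ trivial. Choose a prime other than $p$ which splits in $F$ as $vv^c$. Prescribe $N$ above $p$, the zero matrix at $v$, and $N_{(n)}$ at $v^c$. Case (CM) of Theorem \ref{main_thm} applies with $\mathbf m=(n)$. An essentially conjugate self-dual representation would have the same Jordan type at conjugate places.
\end{proof}

\section{Limits on Hypergeometric Parameters}\label{limits_sec}

\subsection{Separated Parameters}
We show that separated parameters are scarce. The second moment argument is the one used for Glasner's theorem on dilations in \cite{AP}.

\begin{prop}\label{bound_prop}
There is an absolute constant $r_0$ with the following property. In a separated parameter for which the $\alpha_i$ take at least two values, the $\beta_j$ take at most $r_0$ values.
\end{prop}

\begin{proof}
Let $a\ne a'$ be values of the $\alpha_i/d$ in $\R/\Z$. Let $\mathcal B$ be the set of values of the $\beta_j/d$, and let $r=|\mathcal B|$. Choose $s\in(\Z/d\Z)^\times$ uniformly at random. If $x\in\frac1d\Z/\Z$ has order $m$, the mean of $\exp(2\pi isx)$ is $\mu(m)/\varphi(m)$, where $\mu$ is the M\"obius function.

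For $x=a-a'$ this mean is at most $1/2$. So $\cos(2\pi s(a-a'))\le3/4$ with probability at least $1/7$. For such $s$, both arcs between $sa$ and $sa'$ are longer than $1/10$, and $s\mathcal B$ misses one of them. By the Erd\H os--Tur\'an inequality, there are absolute constants $h\geq 1$ and $\varepsilon>0$ such that for these $s$
\[
\sum_{j=1}^h\Big|\frac1r\sum_{b\in\mathcal B}\exp(2\pi ijsb)\Big|^2\ge\varepsilon.
\]
Expand the squares and take the mean over all $s$. Given $b$, $j\le h$ and an integer $D\ge1$, there are at most $hD^2$ elements $b'$ for which $j(b-b')$ has order at most $D$. Hence
\[
\frac\varepsilon7\le h\Big(\frac{hD^2}r+\max_{m>D}\frac1{\varphi(m)}\Big).
\]
Fix $D$ so large that $h/\varphi(m)\le\varepsilon/14$ for all $m>D$. Then $r\le14h^2D^2/\varepsilon$.
\end{proof}

\begin{corollary}\label{dwork_cor}
Let $n>r_0$. If a rank $n$ summand of the Dwork family, of the kind defined in \cite[\S2.1]{AC}, satisfies (R), then its monodromy at infinity has a single Jordan block. This holds in every degree $d$.
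\end{corollary}

\begin{proof}
By \cite[\S1.1]{AC}, such a summand has a parameter with $n$ distinct $\beta_j$, and its Jordan blocks at infinity correspond to the distinct values of the $\alpha_i$. The criterion for (R) given there says that the parameter is separated. Proposition \ref{bound_prop} shows that all the $\alpha_i$ are equal.
\end{proof}

\subsection{The Excluded Primes}

\begin{num}
Proposition \ref{big_prop} fails without $\ell$-admissibility. Suppose that $\ell$ divides every multiplicity of the $\alpha_i$ and of the $\beta_j$. Then $P_A$ and $P_B$ are polynomials in $X^\ell$ modulo $\lambda$. So $A$ and $B$ cyclically permute the $\ell$ subspaces obtained by grouping the monomials according to their degree modulo $\ell$, and the monodromy modulo $\lambda$ is imprimitive.

Now suppose that $N$ has more than $r_0$ blocks, all of size divisible by $\ell$. By Proposition \ref{bound_prop}, any separated parameter which realises $N$ at $0$ or $\infty$ has this defect. These cases of Theorem \ref{intro_cm} would therefore need a different construction. The smallest case left open is $n=6$ and $\ell=2$, with three blocks of size $2$.
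\end{num}

\end{document}
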